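# Genus-g helicoids are not unique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meeks and Rosenberg conjectured that for each $g$ there is exactly one nonflat properly embedded minimal surface in $\mathbb R^3$ with genus $g$ and one end. We disprove this: the number of such surfaces, counted up to similarity, is unbounded as a function of $g$. Our examples are not hyperelliptic. Their handles form two tall towers of catenoidal necks far from the axis.

## 1. Introduction

A *genus-$g$ helicoid* is a nonflat, properly embedded minimal surface in $\mathbb R^3$ with genus $g$ and one end. Hoffman and McCuan [HM] studied the asymptotics of a class of ends that occur on such surfaces. The following is now known.

* **Asymptotics.** Every genus-$g$ helicoid is conformally a once-punctured compact surface and is asymptotic to a helicoid. This is due to Bernstein–Breiner [BB1] and Meeks–Pérez [MP2], following [HM], [HPR], [MR] and Colding–Minicozzi theory.
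* **Existence.** Hoffman, Karcher and Wei [HKW] found a genus-one example. Existence of an embedded one was proved in [WHW] and [HW]. Hoffman, Traizet and White [HTW] proved existence for every $g$. Their examples are hyperelliptic: the quotient by a half-turn about a normal line is a disc [HTW, Theorem 3].
* **Uniqueness.** The helicoid is unique in genus zero (Meeks–Rosenberg [MR]). Every genus-one helicoid has a half-turn symmetry (Bernstein–Breiner [BB2]).

The remaining classification question is the conjecture of Meeks and Rosenberg that, up to similarity, there is exactly one genus-$g$ helicoid for each $g$. It appears as "Finite Topology Conjecture II" in [MP1]. We show that it is false.

**Theorem A.** *For every $M$ there are infinitely many $g$ for which there exist at least $M$ pairwise non-similar genus-$g$ helicoids.*

This follows from a construction.

**Theorem B.** *There are constants $0<\nu_1<\nu_2$ and $r_0$ with the following property. Let $r\ge r_0$ and $n$ be integers, with $n$ odd and $2r^2/n\in[\nu_1,\nu_2]$. Then there is a genus-$g$ helicoid $M_{r,n}$ with $g=2n(2r-1)$ such that:*

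1. *$M_{r,n}$ contains the $x_1$- and $x_3$-axes and is asymptotic to the standard helicoid;*
2. *its conformal compactification is not hyperelliptic;*
3. *two of these surfaces with equal genus and different $r$ are not similar.*

By (2), $M_{r,n}$ is not even conformally equivalent to an example from [HTW]. Our genera are even and large. We make no claim about small genus, in particular about genus one.

**Idea of the proof.** We join $2r$ consecutive sheets of a helicoid by $2r-1$ rings of $n$ catenoidal necks. We do this at two places, exchanged by the half-turn about the axis. Each tower has radius about $e^s$ and lies at distance about $e^S$ from the axis, where $s$ and $S-s$ are comparable to $r$. The net radial force on a tower changes sign as $S/r$ varies, so there is an equilibrium. The gluing errors are exponentially small in $r$, while all losses are polynomial.

The local forces between necks are those of Traizet [T], whose opening of nodes is the model for our gluing. The use of spinors with exponential singularities for helicoidal ends is due to Bobenko [Bo].

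**Notation.** From §3 on, constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of $r$, $n$, all indices and all unknowns. The symbol $o(1)$ refers to $r\to\infty$, with the same uniformity. We write $X=O^*(Y)$ if $|X|\le r^{C}Y$ for such a constant $C$.

## 2. The limiting equilibrium problem

Functions in $H^1_0(-1,1)$ are extended by zero, $\|\cdot\|$ is the $L^2$ norm, and the Fourier transform is unitary. For $0\le\sigma<\mu$ and $\nu>0$ put
$$\mathcal L=-(\mu-\sigma)\partial_t^2+\sigma\nu+\Lambda,\qquad \widehat{\Lambda f}=|\xi|(1+e^{-2\mu|\xi|})\hat f .$$
Equivalently,
$$\Lambda f(t)=\mathrm{p.v.}\!\int (f(t)-f(t'))\,\mathcal J(t-t')\,dt',\qquad \pi \mathcal J(t)=t^{-2}+\operatorname{Re}(t+2i\mu)^{-2}>0 .$$
The operator $\Lambda$ is nonnegative and bounded from $H^1_0$ to $L^2$. Hence $\mathcal L:H^2\cap H^1_0(-1,1)\to L^2(-1,1)$ is an isomorphism, depending smoothly on the parameters. Let $\Phi=\mathcal L^{-1}1$. It is even, and $\Phi'\in C^{1/2}[-1,1]$. Define
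$$P=\|\Phi'\|^2-\nu\|\Phi\|^2,\qquad N=\int\xi^2(1-2e^{-2\mu|\xi|})|\hat\Phi|^2\,d\xi,$$
$$H(Z)=1-\frac i\pi\int_{-1}^1\Phi'(t)\Big(\frac1{Z-\mu-it}+\frac1{Z+\mu-it}\Big)dt .$$
Here $\Phi$ will give the neck sizes, $P$ the force that dilates a tower, $N$ the force that translates it, and $H$ the local pitch along the axis.

**Lemma 1.**

(a) *$\Phi>0$ on $(-1,1)$, and $\Phi'(1)<0$.*

(b) *For parameters in a bounded set, $\|\Phi\|$ is bounded, and $\|\Phi'\|\to\infty$ as $\mu-\sigma\to0$.*

(c) *If $\sigma>0$, then $H>0$ on $i\mathbb R\cup\{\infty\}$.*

*Proof.* (a) The function $\Phi$ is $C^2$ in the interior. At a nonpositive interior minimum we would have $\mathcal L\Phi\le0$. So $\Phi>0$.

Let $m(\xi)=\sigma\nu+|\xi|(1+e^{-2\mu|\xi|})$, and note that $m+\xi m'\ge|\xi|$. For $f\in H^1_0$,
$$\langle m(D)f,tf'\rangle=\tfrac12\int(\xi m'-m)|\hat f|^2 .$$
Pair $\mathcal L\Phi=1$ with $\Phi+t\Phi'$, whose integral is zero. This gives
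$$(\mu-\sigma)\Phi'(1)^2=\tfrac12\int\big(3(\mu-\sigma)\xi^2+m+\xi m'\big)|\hat\Phi|^2>0. \tag{1}$$

(b) We have $\|\Phi\|^2\le C\langle\Lambda\Phi,\Phi\rangle\le C\int\Phi$, which bounds $\|\Phi\|$. Suppose $\|\Phi'\|$ stays bounded along a sequence with $\mu-\sigma\to0$. A weak limit lies in $H^1_0$ and solves $m(D)\Phi=1$ on $(-1,1)$. The same pairing gives (1) with left side zero, which is impossible.

(c) The function $H$ is real on $i\mathbb R$. The function $v=\operatorname{Re}H$ is even in $\operatorname{Re}Z$, harmonic off the segments $\pm\mu+i[-1,1]$, and tends to $1$ at infinity. It is continuous across the open segments. By (a) it tends to $+\infty$ at their endpoints. On the right-hand segment,
$$v(\mu+it)=1-\Lambda\Phi=-(\mu-\sigma)\Phi''+\sigma\nu\Phi ,$$
and the derivative of $v$ in $\operatorname{Re}Z$ jumps by $-2\Phi''$. A nonpositive infimum of $v$ would be attained on this open segment. At such a point $-\Phi''\ge0$, so $v>0$, a contradiction. ∎

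**Lemma 2.** *There are $\mu_1\in(0,1)$, numbers $0<\nu_1<\nu_2$, and a smooth function $\sigma_0(\mu,\nu)\in(0,\mu)$ on $[\mu_1,1]\times[\nu_1,\nu_2]$ such that, at $\sigma=\sigma_0$,*
$$P=0,\qquad \partial_\sigma P>0,\qquad N|_{\mu=\mu_1}<0<N|_{\mu=1}.$$

*Proof.* First take $\sigma=0$, so that $\Phi$ does not depend on $\nu$. We claim that $N\to-\infty$ as $\mu\to0$.

Let $L(\xi)$ be the symbol of $\mathcal L$, and let $E=\int\Phi=\int L|\hat\Phi|^2$, which is bounded. By Cauchy–Schwarz, $(\int\Psi)^2\le E\int L|\hat\Psi|^2$ for all $\Psi\in H^1_0$. Take $\Psi(t)=\tilde\Phi((1+\mu)t)$, where $\tilde\Phi$ is the moving average of $\Phi$ over intervals of length $2\mu$. Since $L(b\xi)\le b^2L(\xi)$ for $b\ge1$, we get
$$\int L(\xi)\Big(1-\frac{\sin^2\mu\xi}{(\mu\xi)^2}\Big)|\hat\Phi|^2\le E\big(1-(1+\mu)^{-3}\big)\le3\mu E .$$
Because $L\ge|\xi|(1+\mu|\xi|)$, this bounds $\int\xi^2\min(1,\mu|\xi|)|\hat\Phi|^2$. Hence $N=-\|\Phi'\|^2+O(1)$, and the claim follows from Lemma 1(b).

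Choose $\mu_0<1$ such that $N<0$ when $\sigma=0$ and $\mu\le\mu_0$. Choose $\nu>3$ so large that $P<0$ when $\sigma=0$ and $\mu\in[\mu_0,1]$. By Lemma 1(b), $P|_{\sigma=0}$ has a largest zero $\mu_*$ in $(0,1]$, and $\mu_*<\mu_0$.

Put $f=-\Phi''-\nu\Phi$. Then $\partial_\sigma\Phi=\mathcal L^{-1}f$, so $\partial_\sigma P=2\langle f,\mathcal L^{-1}f\rangle$. This is positive, because $f=0$ and $\Phi>0$ would force $\nu=\pi^2/4$. Also $P\to+\infty$ as $\sigma\uparrow\mu$. So for $\mu\in(\mu_*,1]$ the function $P$ has a unique zero $\sigma_0\in(0,\mu)$, and $\sigma_0\to0$ as $\mu\downarrow\mu_*$. Thus $N<0$ at $\sigma_0$ for some $\mu_1$ slightly larger than $\mu_*$.

At $\mu=1$ and $P=0$ we have $N\ge(\nu-2e^{-2})\|\Phi\|^2>0$. All these conditions persist for nearby $\nu$. ∎

From now on $\nu=2r^2/n\in[\nu_1,\nu_2]$, $\mu\in[\mu_1,1]$, and $\sigma$ is close to $\sigma_0(\mu,\nu)$. Set
$$S=\pi r\mu,\qquad s=\pi r\sigma,\qquad \varepsilon=e^{-\kappa_0r},$$
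where $\kappa_0>0$ is fixed and so small that $e^{-s}\le\varepsilon^{10}$ and $e^{s-S}\le\varepsilon^{10}$.

## 3. The tower

*Levels* are integers $k$ with $|k|<r$, and $d_k=r-|k|$. *Sheets* are half-integers $l$ with $|l|<r$. Let $A_{kk}=2$ and $A_{k,k\pm1}=-1$, with all other entries zero.

### Neck sizes

Let $e=(e_k)$ be real and even in $k$, with
$$|e_k|\le r^{1/8}d_k^{-1/2}. \tag{2}$$
Put $\omega(t)=(2-3|t|)\mathbf 1_{[-1,1]}(t)$ and
$$\Phi_e=\mathcal L^{-1}\Big(1+\sum_k e_k\,\omega(rt-k)\Big).$$
Let $\langle f\rangle_k=r\int f(t)(1-|rt-k|)_+\,dt$. The function $\omega$ is chosen so that
$$\langle\mathcal L\Phi_e\rangle_k=1+e_k. \tag{3}$$
By (2), $\Phi_e-\Phi$ and its $\sigma$-derivative are $o(1)$ in $H^2$. Define
$$C_k=r\Phi_e(k/r),\qquad c_k=C_k/n,\qquad a_l=C_{l-1/2}-C_{l+1/2},$$
with $C_{\pm r}=0$. Then $r(AC)_k=\langle-\Phi_e''\rangle_k$. Lemma 1(a) and the $H^2$ bound give
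$$C_k\asymp d_k,\quad |a_l|\lesssim1,\quad |a_l-a_{l'}|\lesssim\Big(\frac{|l-l'|}r\Big)^{1/2},\quad \sum_k(AC)_k^2\lesssim\frac1r\asymp\sum_k c_k^2. \tag{4}$$

### Balanced rings

A *neck* is an index $I=(k,m)$ with $m\in\mathbb Z/n$. Write $\bar I=(-k,-m)$ and $A_{II'}=A_{kk'}$. For sizes $c_I>0$ and positions $p_I=e^{\zeta_I}$ define
$$\mathcal E(c,\zeta)=\tfrac12\sum_{I\ne I'}A_{II'}c_Ic_{I'}\log|p_I-p_{I'}|-\sum_Ic_I^2\big(s+\tfrac12-\log c_I\big),$$
$$F_I=\sum_{I'\ne I}\frac{A_{II'}c_Ic_{I'}}{p_I-p_{I'}} .$$
Terms with $A_{II'}=0$ are omitted. The gradient of $\mathcal E$ in $\zeta_I$ is $\overline{p_IF_I}$.

A *ring configuration* has
$$c_I=c_k,\qquad p_I=\exp\big(\varrho_k+i\pi(2m+k)/n\big),\qquad \varrho_0=0,\quad \varrho_{-k}=\bar\varrho_k .$$
Put $f_k=(1+e^{n(\varrho_{k+1}-\varrho_k)})^{-1}$. Summing over roots of unity gives
$$\sum_{I\text{ at level }k}p_IF_I=C_k\Big[(1-\tfrac1n)C_k-C_{k+1}f_k-C_{k-1}(1-f_{k-1})\Big]. \tag{5}$$

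**Lemma 3.** *Let $|\gamma_k|\le\varepsilon^7$ and $\gamma_{-k}=\bar\gamma_k$. There are $\sigma=\sigma_0+o(1)$ and a ring configuration for which (5) equals $\gamma_k$ for all $k$. They are continuous in $(\mu,e,\gamma)$ and Lipschitz in $\gamma$ with constant $O^*(1)$. Moreover $\varrho$ is real when $\gamma=0$, and*
$$|f_k-\tfrac12|\lesssim(rd_k)^{-1/2},\qquad n|\varrho_k|\lesssim1. \tag{6}$$

*Proof.* The sum of the equations is
$$\frac1r\Big(\sum a_l^2-\frac2n\sum C_k^2\Big)=\frac2r\sum\gamma_k .$$
The left side is $P+o(1)$, in $C^1$ with respect to $\sigma$. By Lemma 2 this determines $\sigma$. The partial sums then determine the $f_k$:
$$2C_kC_{k+1}(f_k-\tfrac12)=\sum_{l<k}a_l(a_l-a_{k+1/2})-\frac2n\sum_{k'\le k}C_{k'}^2-2\sum_{k'\le k}\gamma_{k'} .$$
For $k<0$, the right side is $O(d_k^{3/2}r^{-1/2})$ by (4). Uniqueness gives $f_{-k-1}=1-\bar f_k$, which covers $k\ge0$. Finally $n|\varrho_{k+1}-\varrho_k|\lesssim|f_k-\frac12|$, and these numbers have bounded sum. ∎

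Necks at equal or adjacent levels are at distance $\gtrsim1/n$. From
$$\prod_{I\text{ at level }k}|p-p_I|=|p^n-(-1)^ke^{n\varrho_k}| \tag{7}$$
we obtain
$$\partial\mathcal E/\partial c_I=-2sc_k+O(c_k\log r). \tag{8}$$

### Nondegeneracy

Let $\mathcal V$ be the space of variations $(\delta c,\delta\zeta)$ that have sum zero at each level and satisfy $\sum_{\text{level }0}p_I\delta\zeta_I=0$. The last condition removes translations. The space $\mathcal V$ does not depend on the ring configuration.

**Lemma 4.** *At the configuration of Lemma 3, the Hessian $\mathcal H$ of $\mathcal E$ restricted to $\mathcal V$ is invertible, and $\|\mathcal H^{-1}\|=O^*(1)$.*

*Proof.* By the Lipschitz bound we may assume $\gamma=0$. Then every $F_I$ vanishes, and the second variation is $-G(\delta c)+2\sum\delta c_I\operatorname{Re}\mathcal T_I+\mathcal P(\delta\zeta)$, where
$$G=2\sum(s-1-\log c_I)\delta c_I^2-\sum_{I\ne I'}A_{II'}\delta c_I\delta c_{I'}\log|p_I-p_{I'}|,$$
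$$\mathcal T_I=\sum_{I'\ne I}\frac{A_{II'}c_{I'}p_{I'}\delta\zeta_{I'}}{p_{I'}-p_I},\qquad \mathcal P=-\tfrac12\operatorname{Re}\sum_{I\ne I'}A_{II'}c_Ic_{I'}\frac{p_Ip_{I'}(\delta\zeta_I-\delta\zeta_{I'})^2}{(p_I-p_{I'})^2}.$$

*Step 1: eliminating $\delta c$.* For each sheet $l$, place the charges $\delta c_I$ of level $l-\frac12$ and $-\delta c_I$ of level $l+\frac12$ at the points $p_I$. Spread them over disjoint circles of radius $\asymp1/n$. The total charge is zero, so the logarithmic energy is nonnegative. Summing over $l$ gives
$$G\ge(2s-O(\log r))|\delta c|^2\gtrsim r|\delta c|^2 .$$
It therefore suffices to invert the Schur complement $\mathcal P+Q$, where
$$Q(\delta\zeta)=\sup_{\delta c}\Big(2\sum\delta c_I\operatorname{Re}\mathcal T_I-G\Big),\qquad 0\le Q\lesssim|\mathcal T|^2/r .$$

*Step 2: Fourier modes.* By rotational symmetry, and since $n$ is odd, both forms split over the modes
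$$\delta\zeta_I=u_kp_I^{\,j}+v_kp_I^{-j},\qquad 1\le j<n/2 ,$$
with complex $u_k,v_k$. For $j=1$ we have the constraint $v_0=0$. By (6), $|p_I|^{j}\asymp1$. Write $\Delta u=u_{k+1}-u_k$ and
$$\|u\|_j^2=\sum C_kC_{k+1}|\Delta u|^2+j^2\sum c_k^2|u_k|^2 .$$
These norms agree with the Euclidean norm up to powers of $r$. Hardy's inequality and (4) give
$$\sum|u_k-u_0|^2\lesssim\sum C_kC_{k+1}|\Delta u|^2,\qquad \sum(AC)_k^2|u_k|^2\lesssim\|u\|_1^2. \tag{9}$$

Let $f_k^+=f_k$ and $f_k^-=1-f_{k-1}$. Fix $p$ at level $k$, let $p'$ run over level $k\pm1$, and put $b=p'/p$ and $f=f_k^\pm$. Geometric series give
$$\sum\frac{b^{j+1}}{b-1}=n(1-f),\qquad \sum\frac{b^{1-j}}{b-1}=-nf,\qquad \sum\frac{b^{j+1}}{(1-b)^2}=-n(1-f)(nf-j).$$
The last formula also holds for $j=0$. If $b$ runs over the $n$-th roots of unity other than $1$, then for $0\le j<n$
$$\sum\frac{b^{j+1}}{b-1}=\frac{n-1}2-j,\qquad \sum\frac{b(b^j-1)}{(1-b)^2}=\frac{j(n-j)}2 .$$
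Use these sums and the vanishing of (5). The result is $\mathcal T_I=p_I^j(\mathcal T^+u)_k+p_I^{-j}(\mathcal T^-v)_k$ and $\mathcal P=-2n\operatorname{Re}\beta_j(u,v)$, where
$$(\mathcal T^+u)_k=\big((AC)_k-2(j+1)c_k\big)u_k-\sum_\pm C_{k\pm1}(1-f_k^\pm)(u_{k\pm1}-u_k),$$
$$(\mathcal T^-v)_k=2(j-1)c_kv_k+\sum_\pm C_{k\pm1}f_k^\pm(v_{k\pm1}-v_k),$$
$$\beta_j=\sum C_kC_{k+1}\Big[(1-f_k)\big(f_k-\tfrac jn\big)u_{k+1}-f_k\big(1-f_k-\tfrac jn\big)u_k\Big]\Delta v+j(j-1)\sum c_k^2u_kv_k .$$
In particular, by (9),
$$Q\lesssim\frac nr\big(\|u\|_j^2+\|v\|_j^2\big). \tag{10}$$

*Step 3: $j\ge2$.* By (6),
$$\operatorname{Re}\beta_j(u,\bar u)=\Big(\frac14-\frac j{2n}\Big)\sum C_kC_{k+1}|\Delta u|^2+j(j-1)\sum c_k^2|u_k|^2+o(1)\|u\|_j^2 .$$
This is $\gtrsim\|u\|_j^2$. That is immediate for $j\le n/4$. For $j>n/4$, the second term alone controls $\|u\|_j^2$. Pairing $(u,v)$ with $(\bar v,\bar u)$ shows that $\mathcal P/n$ has bounded inverse in these norms. By (10), so does $(\mathcal P+Q)/n$.

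*Step 4: $j=1$.* Here $\mathcal P$ has a kernel, and we show that $Q$ removes it. Define $u^0$ by $u^0_0=1$ and the vanishing of every square bracket in $\beta_1$. By (6),
$$|\Delta u^0|\lesssim|f_k-\tfrac12|/n,\qquad u^0=1+O(1/n).$$
Then $\beta_1(u,v)=\sum m_k\Delta(u/u^0)\Delta v$ with $m_k\asymp C_kC_{k+1}$. So $\mathbb Cu^0$ is the kernel of $\mathcal P$. By (9), $\mathcal P/n$ has bounded inverse on the complement $\mathcal Z=\{u_0=v_0=0\}$.

For $|\kappa|=1$, test the supremum defining $Q(\kappa u^0)$ on multiples of $\delta c_I=c_k\operatorname{Re}(\kappa p_I/|p_I|)$. The sum of the balance equations says that $\sum c_k(AC)_k=2\sum c_k^2$. Hence
$$\sum\delta c_I\operatorname{Re}\mathcal T_I=\frac n2\Big(\sum c_k\big((AC)_k-4c_k\big)+o(1)\sum c_k^2\Big)=-(1+o(1))\,n\sum c_k^2 .$$
For a neck $p$, and $p'$ running over the same or an adjacent level, a Riemann sum gives
$$\sum_{p'\ne p}\frac{p'}{|p'|}\log|p-p'|=-\frac n2\frac p{|p|}+O(\log n).$$
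Therefore
$$G(\delta c)=\frac{n^2}4\sum c_k(Ac)_k+O\Big(rn\sum c_k^2\Big)\lesssim rn\sum c_k^2 .$$
It follows that $Q(\kappa u^0)\gtrsim\frac nr\sum c_k^2\asymp\frac nr\|u^0\|_1^2$.

Thus $(\mathcal P+Q)/n$ has bounded inverse on $\mathcal Z$ and is $\gtrsim1/r$ on $\mathbb Cu^0$. By (10), its off-diagonal block is $O(1/r)$. Eliminating $\mathcal Z$ changes the form on $\mathbb Cu^0$ by only $O(r^{-2})$, so that form remains $\gtrsim 1/r$. ∎

## 4. Weierstrass data

Write $f^*(z)=\overline{f(-\bar z)}$. Given a function $R$, put $\psi_1=e^{z/2}R$ and $\psi_2=e^{-z/2}R^*$. With $w=x_1+ix_2$, the formulas
$$dw=\tfrac12\big(\psi_1^2dz+\overline{\psi_2^2dz}\big),\qquad dx_3=\operatorname{Im}(\psi_1\psi_2\,dz),\qquad (w,x_3)(0)=0 \tag{11}$$
locally define a conformal minimal immersion wherever $(\psi_1,\psi_2)$ is holomorphic and nonzero. The imaginary axis maps into the $x_3$-axis. The *mirror map* $z\mapsto-\bar z$ induces the half-turn $w\mapsto-w$. For $R=1$ we get the standard helicoid $(e^{i\theta}\sinh\xi,\theta)$, where from now on $z=\xi+i\theta$.

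Each neck $I$ at level $k$ has two *sides* $J=I^\pm$, lying on the sheets $l=k\pm\frac12$. In a formula involving $J$, the symbols $\pm$, $I$ and $l$ refer to $J$. Put $J'=I^\mp$ and $\bar J=\bar I^{\mp}$.

Our unknowns are the following.

| Unknown | Range |
|---|---|
| $\mu$ | $[\mu_1,1]$ |
| $e_k\in\mathbb R$ | as in (2) |
| $\gamma_k\in\mathbb C$, $y\in\mathcal V$ | modulus $\le\varepsilon^7$ |
| $\chi_J\in\mathbb C$ | modulus $\le\varepsilon^8$ |
| $\phi_I\in\mathbb R$, $o_I\in\mathbb C$ | modulus $\le\varepsilon^9$ |
| $\tau_{J,m},\tau'_{J,m}\in\mathbb C$ $(m\ge1)$ | modulus $\le4^{-m}\varepsilon^9$ |
| $\lambda_l\in\mathbb C$ | modulus $\le\log r$, consecutive differences of modulus $\le(\log r)/r$ |
| $\lambda'_l\in\mathbb C$ | modulus $\le(\log r)/r$ |

We impose a symmetry: replacing $k,l,I,J$ by $-k,-l,\bar I,\bar J$ conjugates each unknown, except that $o_{\bar I}=-\bar o_I$. The unknowns then range over a convex set $\mathcal K$ that is compact in the product topology.

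Take the ring configuration of Lemma 3 and add $y$ to $(c,\zeta)$. Denote the resulting sizes and positions by $c_I,p_I$. Define
$$z_l=S+i\pi l+\lambda_l,\qquad \rho_l=e^{s-S}(1+\lambda'_l),$$
$$p_J=p_I\pm o_I,\qquad z_J=z_l+\rho_lp_J,\qquad q_J=\pm c_I(1+\chi_J),\qquad \phi_J=\pm\phi_I .$$
Near $z_l$ we use the coordinate $p$, and near $z_J$ the coordinate $x=x_J$, given by
$$z=z_l+\rho_lp,\qquad p=p_J+c_Ie^{-s+2i\phi_J}x .$$
Let $\mathcal D$ be the closed right half-plane minus the discs $|x_J|<1$.

### The main term

Set
$$h(z)=1+i\sum_J\Big(\frac{q_J}{z-z_J}+\frac{\bar q_J}{z+\bar z_J}\Big),\qquad\text{so that } h^*=h.$$
The $q_J$ on sheet $l$ have sum $a_l+O^*(\varepsilon^8)$. Hence $h(\pi rZ)=H(Z)+o(1)$ on a fixed neighbourhood of the circle $i\mathbb R\cup\{\infty\}$ in the Riemann sphere.

By Lemma 1(c), $\log h(\pi rZ)$ is bounded and holomorphic on a smaller fixed neighbourhood. Laurent splitting along the circle gives $\log h=K+K^*$ with $K(\infty)=0$. Here $K(\pi rZ)$ is bounded and holomorphic on a fixed neighbourhood of the closed right half-sphere. In particular,
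$$|K|\lesssim1,\qquad |K'(z)|\lesssim r/(r+|z|)^2\qquad(\operatorname{Re}z\ge-\sqrt r).$$
Let $R_0=e^{K/2}$, continued to the left half-plane by $R_0R_0^*=h$. A superscript $0$ will denote an object formed from $R_0$.

On the right half-plane, integration by parts gives
$$W(z):=\tfrac12\int_0^z(\psi_1^0)^2dz=\tfrac12e^{z+K}(1+O(1/r))+O(1). \tag{12}$$
So for $\operatorname{Re}z\ge S/2$ we can write $W=\frac12e^{z+\Omega}$, with $\Omega=K+O(1/r)$. Cauchy's estimate gives $\Omega'=O(1/r)$.

### The tails

Finally set $R=R_0+\sum_J\big(T_J+(T'_J)^*\big)$, where
$$T_J=R_0(z_l)\sum_{m\ge1}\tau_{J,m}x_J^{-m},\qquad T_J'=\frac{\pm ie^s}{\rho_lR_0(z_l)}\sum_{m\ge1}\tau'_{J,m}x_J^{-m-1}.$$
The symmetry of the unknowns gives $R(\bar z)=\overline{R(z)}$. Put $\mathfrak m=1+\sum_J|z-z_J|^{-1}$. On $\mathcal D$,
$$|R-R_0|=O^*(\varepsilon^9e^{-S}\mathfrak m),\quad |R^*-R_0^*|=O^*(\varepsilon^9\mathfrak m),\quad |R^*|\lesssim\mathfrak m,\quad \mathfrak m=O^*(e^{\min(S,\xi)}). \tag{13}$$

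### Local expansions

On sheet $l$ normalize the spinors by $\hat\psi_1=\psi_1/\psi_1^0(z_l)$ and $\hat\psi_2=-i\rho_l\psi_1^0(z_l)\psi_2$. On $|p|\le3$,
$$\hat\psi_1^0=1+O^*(\varepsilon^{10}),\qquad \hat\psi_1^0\hat\psi_2^0=\sum_{J\text{ on }l}\frac{q_J}{p-p_J}+O^*(\varepsilon^{10}), \tag{14}$$
with holomorphic errors. Near $z_J$ put
$$U^J=e^{i\phi_J}\hat\psi_1,\qquad V^J=\pm e^{-s+i\phi_J}x\,\hat\psi_2 .$$
Every other singular point is at $x$-distance at least $e^s/r^C$. So on $\frac13\le|x|\le4$,
$$\begin{aligned}U^J&=U^{J,0}+e^{i\phi_J+(z-z_l)/2}\textstyle\sum\tau_{J,m}x^{-m}+O^*(\varepsilon^9e^{-s}),\\ V^J&=V^{J,0}+e^{i\phi_J-(z-z_l)/2}\textstyle\sum\tau'_{J,m}x^{-m}+O^*(\varepsilon^9e^{-s}),\end{aligned} \tag{15}$$
$$U^{J,0}=e^{i\phi_J}+O^*(\varepsilon^{10}),\qquad V^{J,0}=e^{-i\phi_J}(1+\chi_J)+O^*(\varepsilon^{10}). \tag{16}$$
Apart from the two series, every term and factor on the right is holomorphic on $|x|\le4$. The functions $U^{J,0}$, $V^{J,0}$ and the exponentials have $x$-derivative $O^*(e^{-s})$. We write $U^J_m,V^J_m$ for Laurent coefficients on $|x|=1$.

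### Positions

Consider paths in $\mathcal D\cap\{\xi\le S+2\log r\}$ of length $O^*(1)$, made of $O^*(1)$ segments and circular arcs. Along them $\int\mathfrak m\,|dz|=O^*(1)$. Integrating (11) from $0$ and using (13) gives
$$w=W+O^*(1),\qquad x_3=\operatorname{Im}\int h\,dz+O^*(\varepsilon^9).$$
At an endpoint on sheet $l$ with $|p|\le3$, this yields
$$\frac{w-W(z_l)}{\rho_lW'(z_l)}=p+O^*(\varepsilon^{10}), \tag{17}$$
$$x_3=Y_l+\sum_{J\text{ on }l}\pm c_I\log|p-p_J|+O^*(\varepsilon^8), \tag{18}$$
where
$$Y_l=\operatorname{Im}z_l+a_l\log|\rho_l|+\sum_{l'\ne l}a_{l'}\log|z_l-z_{l'}|+\sum_{l'}a_{l'}\log|z_l+\bar z_{l'}| .$$
The constant of integration in (18) vanishes by symmetry. Put $B_k=Y_{k+1/2}-Y_{k-1/2}$.

**Lemma 5.** $B_k-2sc_k=-\pi e_k+O(d_k^{-1/2})$.

*Proof.* Setting $\lambda=\lambda'=0$ changes $B_k$ by $O(\log^2r/r)$. After this change, the first two terms of $Y_l$ contribute
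$$\pi-(S-s)(AC)_k=\pi-\pi(\mu-\sigma)\langle-\Phi_e''\rangle_k .$$
The third term contributes $\sum_l a_l\,\mathfrak k(k-l)$, where $\mathfrak k$ is odd and $\mathfrak k(t)=1/t+O(|t|^{-3})$.

The number $a_l$ is the mean of $-\Phi_e'$ over the cell of length $1/r$ centred at $l/r$. Compare the sum, cell by cell, with
$$-\,\mathrm{p.v.}\!\int_{-1}^1\frac{\Phi_e'(t)\,dt}{k/r-t}.$$
By oddness, on the cells with $|k-l|<d_k$ we may first subtract $\Phi_e'(k/r)$ from $\Phi'_e$. The Hölder bound shows that these cells give an error $O(r^{-1/2})$. The other cells give $O(1/d_k)$. The fourth term contributes a Riemann sum with a smooth kernel. Together the third and fourth terms give $-\pi(\Lambda\Phi_e)(k/r)+O(d_k^{-1/2})$.

Also $2sc_k=\pi\sigma\nu\Phi_e(k/r)$. Now $\Lambda\Phi_e$ is the sum of a uniformly $C^{1/2}$ function and bounded multiples of $\log(1\pm t)$. So replacing point values by the averages $\langle\cdot\rangle_k$ costs $O(d_k^{-1/2})$. The lemma follows from (3). ∎

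## 5. Solving the gluing and period equations

For each $J$ fix a path of the above type from $0$ to the point $x_J=1$, continuously in the unknowns. It can follow the imaginary axis, a horizontal line, the circle $|p|=2$, a radius, and the circle $|x_J|=1$. Choose conjugate paths for $J$ and $\bar J$.

Let $\omega_J$ be the left side of (17) at the end of this path. Define
$$D_I=x_3\big|_{x_{I^+}=1}-x_3\big|_{x_{I^-}=1},$$
$$\mathfrak F_I=\tfrac12\sum_{J=I^\pm}\operatorname{Res}_{p_J}\hat\psi_2^2\,dp=\tfrac12c_Ie^s\sum_{J=I^\pm}\big((V^J)^2\big)_1 .$$

**Proposition 6.** *For large $r$ there is a point of $\mathcal K$ at which, for all indices,*
$$V^J(x)=\overline{U^{J'}(1/\bar x)},\qquad \operatorname{Im}\sum_mU_m^{I^+}\overline{U_m^{I^-}}=0,\qquad \mathfrak F_I=0, \tag{19}$$
$$\omega_{I^+}=\omega_{I^-},\qquad D_I=0,\qquad W(z_l)=\tfrac12e^{S+i\pi l},\qquad \rho_lW'(z_l)=\tfrac12e^{s+i\pi l}. \tag{20}$$

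*Proof.* To each unknown we attach a *residual*. Each residual is continuous on $\mathcal K$ and has the same symmetry as its unknown. For every unknown except $\mu$, we check that the unknown minus its residual lies in the prescribed range.

*The unknowns $\tau,\tau',\chi,\phi,o$.* The residuals are the left sides below, and the estimates follow from (15)–(17):
$$U^J_{-m}-\overline{V^{J'}_m}=\tau_{J,m}+4^{-m}O^*(\varepsilon^{10}),\qquad V^J_{-m}-\overline{U^{J'}_m}=\tau'_{J,m}+4^{-m}O^*(\varepsilon^{10}),$$
$$V_0^J-\overline{U_0^{J'}}=\chi_J+O^*(\varepsilon^9),\qquad \tfrac12\operatorname{Im}\sum_mU_m^{I^+}\overline{U_m^{I^-}}=\phi_I+O^*(\varepsilon^{10}),$$
$$\tfrac12(\omega_{I^+}-\omega_{I^-})=o_I+O^*(\varepsilon^{10}).$$

*The unknowns $\lambda,\lambda'$.* The residuals are $\lambda_l+\Omega(z_l)$ and $1+\lambda'_l-(1+\Omega'(z_l))^{-1}$. The required bounds follow from $\Omega=O(1)$ and $\Omega'=O(1/r)$. The vanishing of these residuals gives the last two equations in (20).

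*The unknowns $\gamma,y,e$.* By (15), on $|x|=1$ the function $V^J-V^{J,0}$ is a series of negative powers of size $O(\varepsilon^9)$, plus $O^*(\varepsilon^9e^{-s})$. The nonconstant part of $V^{J,0}$ is $O^*(e^{-s})$. So the tails change $((V^J)^2)_1$ by $O^*(\varepsilon^9e^{-s})$. With (14) this gives $\mathfrak F_I=F_I+O^*(\varepsilon^8)$. Together with (18),
$$\Xi:=\big(D_I,\ \overline{p_I\mathfrak F_I}\big)_I=\nabla\mathcal E+(B_k,0)_I+O^*(\varepsilon^8). \tag{21}$$

Expand $\nabla\mathcal E$ about the ring configuration. The quadratic remainder is $O^*(\varepsilon^{14})$. By rotational symmetry, the zeroth-order term is constant at each level, and the linear term has sum zero at each level. Let $\Pi$ be the orthogonal projection onto $\mathcal V$. Lemmas 3–5 and (8) give the three residuals and their estimates:
$$\sum_{\text{level }k}p_I\mathfrak F_I=\gamma_k+O^*(\varepsilon^8),\qquad \mathcal H^{-1}\Pi\,\Xi=y+O^*(\varepsilon^8),$$
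$$-\frac1{\pi n}\sum_{\text{level }k}D_I=e_k+O(d_k^{-1/2}).$$

*The unknown $\mu$.* Its residual is the real number $\Theta=-\frac2re^{S-s}\sum_I\mathfrak F_I$. Estimate (21) is too crude for this quantity, so we use the residue theorem:
$$\Theta=\frac1r\sum_l\frac{1+\lambda_l'}{2\pi i}\oint_{|z-z_l|=1}\psi_1^0(z_l)^2\,\psi_2^2\,dz .$$
On these circles, up to $O^*(\varepsilon^8)$, the integrand is
$$e^{z_l-z+K(z_l)-K(z)}\Big(1+i\sum_{l'}\Big(\frac{a_{l'}}{z-z_{l'}}+\frac{a_{l'}}{z+\bar z_{l'}}\Big)\Big)^2 .$$
Its residue at $z_l$ is
$$a_l^2(1+K'(z_l))+2ia_l-2\sum_{l'\ne l}\frac{a_la_{l'}}{z_l-z_{l'}}-2\sum_{l'}\frac{a_la_{l'}}{z_l+\bar z_{l'}} .$$
This is $O(\log r)$, so the factors $1+\lambda'_l$ change $\Theta$ by $o(1)$. The second and third terms each sum to zero over $l$. Therefore
$$\Theta=\int\Phi'^2-\frac2\pi\iint\frac{2\mu\,\Phi'(t)\Phi'(t')}{4\mu^2+(t-t')^2}\,dt\,dt'+o(1)=N+o(1).$$
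By Lemma 2, $\Theta<0$ when $\mu=\mu_1$, and $\Theta>0$ when $\mu=1$.

*The fixed point.* Subtract from each unknown its residual, and replace $\mu-\Theta$ by the nearest point of $[\mu_1,1]$. For large $r$ this defines a continuous map $\mathcal K\to\mathcal K$. By the Schauder–Tychonoff theorem it has a fixed point. The signs of $\Theta$ exclude $\mu=\mu_1$ and $\mu=1$, so all residuals vanish there.

It remains to show that $\Xi=0$. It has sum zero at each level and is orthogonal to $\mathcal V$. Hence all $D_I$ vanish, and $\mathfrak F_I=0$ away from level $0$. At level $0$ we have $p_I\mathfrak F_I=b\,e^{2\pi im/n}$ for some $b\in\mathbb C$. Then $0=\sum\mathfrak F_I=bn(1+o(1))$, so $b=0$. ∎

## 6. The surface

Fix a solution given by Proposition 6. By (20), near $z_J$ formula (11) becomes
$$e^{-i\pi l}dw=\frac{c_I}2\Big((U^J)^2dx-\overline{(V^J)^2x^{-2}dx}\Big),\qquad dx_3=\pm c_I\operatorname{Re}\Big(U^JV^J\frac{dx}x\Big). \tag{22}$$

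By the first equation in (19), the forms (22) for $J$ and $J'$ agree under $x\mapsto1/\bar x$. The second equation then says that the period of $dx_3$ around $|x|=1$ vanishes. The period of $e^{-i\pi l}dw$ is $2\pi ie^{-s}\overline{\mathfrak F_I}=0$. Thus $(w,x_3)$ is single-valued on $\mathcal D$, and by reflection on its mirror image. By (20), the functions $e^{-i\pi l}w$ and $x_3$ themselves agree on the two sides of each neck.

Take the union of $\mathcal D$ and its mirror image. For each $J$, glue the circle $|x_J|=1$ to the mirror image of the circle $|x_{J'}|=1$, using $x_{J'}=1/\bar x_J$. The transition maps are holomorphic. The sheets of $J$ and $J'$ differ by one, and the mirror map changes the sign of $w$. Hence $(w,x_3)$ extends analytically across the glued circles.

By (13), $\psi_1\ne0$ on $\mathcal D$. We obtain a minimal immersion of a connected Riemann surface $M_{r,n}$ with one puncture, $z=\infty$. There is one handle for each $J$, so the genus is $2n(2r-1)$.

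The function $R$ is holomorphic at $\infty$ with value $1$, and $RR^*=R(z)R(-z)$ is even. Also $x_3=0$ on the real axis. Consequently
$$x_3-\theta\to0,\qquad \frac w{e^{i\theta}\sinh\xi}\to1\qquad\text{as }z\to\infty,\ \xi>0. \tag{23}$$
So the immersion is proper. The real and imaginary axes map onto the $x_1$- and $x_3$-axes. The end has Gauss map $e^zR/R^*$, up to a constant factor, and height differential $-iRR^*dz$. It is therefore an end of the kind treated in [HM]. By (23), its asymptotic helicoid is the standard one.

**Proposition 7.** *$M_{r,n}$ is embedded.*

*Proof.* *Step 1: filling the holes.* By (15), (16) and (22), each annulus $\frac13\le|x_J|\le3$, translated and scaled by $1/c_I$, is $C^1$-close to a piece of a vertical catenoid. Remove the *tubes* $\frac12<|x_J|<2$ from the surface. Cap the circles $|x_J|=2$ by nearly horizontal graphical discs, parametrized by $|x_J|\le2$. This defines a *filled* map $(w,x_3)$ on the whole right half-plane.

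*Step 2: the filled half is a multigraph.* Outside the discs $|x_J|<2$, the function $\psi_2/\psi_1$ is bounded and holomorphic on the right half-plane. Its modulus is $1$ on the imaginary axis and $\frac12+o(1)$ on the circles. Hence $|\psi_2|<|\psi_1|$ there for $\xi>0$, and $w$ has positive Jacobian. The filled map $w$ is therefore a local homeomorphism on $\xi>0$.

Next, uniformly for $\xi>0$,
$$w=e^{i\theta+K(z)}\sinh\xi\,(1+o(1)). \tag{24}$$
For $\xi\le\sqrt r$ this follows from
$$w=\tfrac12e^{i\theta}\int_0^\xi\big(e^tR(t+i\theta)^2+e^{-t}R(-t+i\theta)^2\big)dt$$
and $K'=O(1/r)$. For $\xi\ge\sqrt r$ it follows from (12) and (13), by integrating horizontally from the axis and going around the discs.

By (24), $\log w$ is a proper local homeomorphism from the open half-plane to $\mathbb C$. Hence it is a homeomorphism. So the filled half is the graph of a function $u(t,\vartheta)$ over the universal cover $\{w=te^{i\vartheta}:t>0,\ \vartheta\in\mathbb R\}$. The caps of sheet $l$ lie near $\vartheta=\pi l$.

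*Step 3: the sheets are ordered.* We claim that
$$\delta(t,\vartheta)=u(t,\vartheta+\pi)-u(t,\vartheta)>0 .$$
First suppose that one of the two points lies in a cap. The points then lie on sheets $k-\frac12$ and $k+\frac12$ for some $|k|\le r$. There are three cases.

* The cap belongs to a neck at level $k$. Then $\delta>0$ by the catenoidal description in Step 1.
* The cap belongs to level $k\pm1$, and $|k|<r$. By (17) and (20), the $p$-coordinates of the two points differ by $O^*(\varepsilon^{10})$. Both points are thus at distance $\gtrsim1/n$ from the necks of level $k$. By (7), the sum of the logarithms in (18) over level $k$ is $O(1)$, and the sums over levels $k\pm1$ are bounded above. Hence $\delta\ge B_k-O(c_k)$. Equations (8), (21) and $D_I=0$ give $B_k=2sc_k+O(c_k\log r)$. So $\delta>0$.
* We have $k=r$; the case $k=-r$ is symmetric. By (24), the upper point has $z=z_{r-1/2}+i\pi+o(1)$. Its height differs from $Y_{r-1/2}-a_{r-1/2}\log|\rho_{r-1/2}|$ by $O(\log r)$. The cap has height at most $Y_{r-1/2}+O(1)$. Hence $\delta\ge C_{r-1}(S-s)-O(\log r)>0$.

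Next, $u$ extends continuously to $t=0$. There $\vartheta=\theta+\arg R(i\theta)^2$ and $x_3(i\theta)$ are both strictly increasing in $\theta$. So $\delta>0$ at $t=0$. By (23), $\delta\to\pi$ at infinity.

Away from the caps, $\delta$ is the difference of two minimal graphs. The strong maximum principle now excludes a nonpositive minimum. This proves the claim.

*Step 4: conclusion.* Over a point $te^{i\vartheta}\ne0$, the filled half and its rotated copy have heights $u(t,\vartheta+j\pi)$, $j\in\mathbb Z$. By Step 3 these are strictly increasing in $j$. Each tube is embedded and lies strictly between two consecutive filled sheets. Distinct tubes between the same two sheets have disjoint projections, by (17). Finally, by (24), only the imaginary axis maps to the $x_3$-axis, and it does so injectively. ∎

## 7. Proofs of the theorems

**Proof of Theorem B.** Existence and (1) were proved in §6.

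(2) By the symmetry of the data, $z\mapsto-z$ induces a holomorphic involution of the compactification. It fixes $0$ and $\infty$. Any other fixed point lies on a glued circle. The involution sends the point $x$ of the circle of $I^\pm$ to the point $\bar x$ of the circle of $\bar I^\pm$. Since $n$ is odd, $\bar I=I$ holds only for $I=(0,0)$. So there are exactly six fixed points.

On a hyperelliptic surface of genus $g>2$, the hyperelliptic involution has $2g+2>6$ fixed points. Every other nontrivial automorphism descends to a nontrivial Möbius map of the quotient sphere, and so has at most four. Hence our surface is not hyperelliptic.

(3) A similarity between two of our surfaces preserves the asymptotic helicoid. It is therefore an isometry preserving the vertical direction.

By Steps 1 and 2 above, the normal of $M_{r,n}$ is horizontal exactly on the axis and on one closed curve in each tube. By (18) and the rotational symmetry of the ring configuration, the curves at a given level lie at a common height, up to $O^*(\varepsilon^7)$. Applying (18) on sheet $k+\frac12$ shows that level $k+1$ lies above level $k$ by
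$$(c_k+c_{k+1})(s+O(\log r))\gtrsim1/r .$$
Since $g\asymp r^3$, the $1/g$-neighbourhood in $\mathbb R$ of the set of heights of these closed curves has exactly $2r-1$ components. So the surface determines $r$. ∎

**Proof of Theorem A.** Choose odd positive integers $b_1<\dots<b_M$ with $(b_M/b_1)^3<\nu_2/\nu_1$, and let $B=b_1\cdots b_M$. For odd $t,t'$ define $r_i$ and $n_i$ by
$$2r_i-1=b_it,\qquad n_i=Bt'/b_i .$$
Then $n_i$ is odd, and
$$\frac{2r_i^2}{n_i}=(1+o(1))\frac{b_i^3t^2}{2Bt'}\qquad(t\to\infty).$$
For every large odd $t$ we can choose an odd $t'$ so that all these ratios lie in $[\nu_1,\nu_2]$. The surfaces $M_{r_i,n_i}$ all have genus $2Btt'$. By Theorem B(3) they are pairwise non-similar. ∎
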